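\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lm}[Th]{Lemma}
\newtheorem{Co}[Th]{Corollary}
\newtheorem{Pro}[Th]{Proposition}
\theoremstyle{definition}
\newtheorem{Rem}[Th]{Remark}
\newtheorem{Ex}[Th]{Example}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Alb}{\operatorname{Alb}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\ddb}{i\partial\bar\partial}
\title{MATRIX REPRESENTATIONS OF K\"AHLER GROUPS\\ OVER COMMUTATIVE RINGS}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
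We prove a factorization theorem for representations of K\"ahler groups over rings of positive characteristic. It implies that a compact K\"ahler manifold of any dimension has a holomorphically convex universal covering if its fundamental group is linear over some commutative ring, for instance over a field of any characteristic. In characteristic $p$ such groups are virtually residually solvable. The case of an arbitrary residually solvable group is not settled.
\end{abstract}

\section{Introduction.}

{\bf 1.1.} Let $M$ be a compact K\"ahler manifold with universal covering $M_u$. Brudnyi [Br] studied the complex triangular representations of $\pi_1(M)$ and their deformations in $GL_n(\C)$. He showed that they factor through the Albanese map of one finite covering of $M$. He deduced that $M_u$ is holomorphically convex when the triangular representations separate the elements of $\pi_1(M)$. We prove a factorization theorem and a convexity theorem in which the matrices need not be triangular and the coefficients need not be complex. The essential case is that of positive characteristic.

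By a {\em variety} we mean a connected normal compact complex space that has a K\"ahler resolution. Compact K\"ahler manifolds and normal projective varieties are examples. All rings are commutative. For $n\geq1$ and $m\geq2$ put
$$
G_n(M)=\bigcap_R\ \bigcap_{\xi:\pi_1(M)\to GL_n(R)}\Ker\xi ,\qquad
G_{n,m}(M)=\bigcap_{mR=0}\ \bigcap_{\xi:\pi_1(M)\to GL_n(R)}\Ker\xi .
$$
Here $R$ runs over all rings in the first formula, and over the rings killed by $m$ in the second.

\begin{Th}\label{main}
Let $M$ be a variety. There are a finite unramified Galois covering $M'\to M$ with $G_{n,m}(M)\subset\pi_1(M')$, and a holomorphic surjection $s:M'\to S$ with connected fibres onto a normal compact space, with the following properties.

{\rm (a)} $\Ker s_*\subset\Ker\xi$ for every $\xi:\pi_1(M)\to GL_n(R)$ with $mR=0$.

{\rm (b)} There are a compact K\"ahler manifold $N$, a generically finite surjection $N\to M'$ and a holomorphic map from $N$ to a complex torus whose Stein factorization is finite over $S$.

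{\rm (c)} The covering of $S$ defined by $s_*(G_{n,m}(M))$ is a Stein space.

In particular, $M_u/G_{n,m}(M)$ is holomorphically convex.
\end{Th}

\begin{Rem}
The new assertion is (c). For projective $M$ and representations over fields, the map $s$ was constructed by Deng and Yamanoi [DY]. Their method, which we also use for (a) and (b), goes back to Katzarkov, Zuo and Eyssidieux [Ka], [Z], [E].
\end{Rem}

\begin{Ex}
1. Let $R$ be a finitely generated $\F_p$-algebra. Choose a maximal ideal over each associated prime and let $I$ be their product. Then $\bigcap I^k=0$, so the congruence subgroup of level $I$ in $GL_n(R)$ has finite index and is residually a finite $p$-group. Thus $\pi_1(M)/G_{n,p}(M)$ has a subgroup of finite index that is separated by triangular representations over $\F_p$. That subgroup is residually solvable.

2. The family of all representations cannot be replaced by a single one. Let $M$ be a simple abelian surface and let $\xi$ map $\pi_1(M)$ onto $t^{\Z}\subset\F_p(t)^*$. Then $M_u/\Ker\xi=\C^2/\Z^3$ is not Stein and contains no compact curve. So it is not holomorphically convex.
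\end{Ex}

{\bf 1.2.} Shafarevich asked whether $M_u$ is always holomorphically convex. After [Br], the answer was shown to be positive when $\pi_1(M)$ is linear over $\C$. This is due to Eyssidieux [E] and Eyssidieux, Katzarkov, Pantev and Ramachandran [EKPR] for projective manifolds, and to Campana, Claudon and Eyssidieux [CCE] for K\"ahler manifolds. Singular and open varieties are treated in [DYK] and [BBT]. A recent preprint [O] gives a counterexample to the general statement.

Over a field of positive characteristic, the best result we know is [DY, Th.~B]. It concerns normal projective varieties with a faithful representation and with $\Gamma$-dimension at most two, for example surfaces. An extension to all normal projective varieties is announced in [DY], but we know of no available proof. Theorem \ref{main} contains that extension. It also covers K\"ahler manifolds and does not assume faithfulness. Combined with [CCE] it gives

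\begin{Th}\label{rings}
For every compact K\"ahler manifold $M$ and every $n$, the covering $M_u/G_n(M)$ is holomorphically convex.
\end{Th}

\begin{Co}\label{linear}
The universal covering of $M$ is holomorphically convex in each of the following cases:

{\rm (1)} $M$ is a compact K\"ahler manifold and $\pi_1(M)$ embeds in $GL_n(R)$ for some commutative ring $R$;

{\rm (2)} $M$ is a variety and $\pi_1(M)$ embeds in $GL_n(K)$ for some field $K$ of positive characteristic.
\end{Co}

{\bf 1.3.} We now let the size of the matrices vary, as in [Br]. A {\em matrix representation} is a homomorphism into $GL_n(R)$ for some $n$ and some ring $R$.

\begin{Th}\label{crit}
Let $M$ be a compact K\"ahler manifold. Assume that for every connected analytic subset $Z\subset M$, if $\pi_1(Z)$ has finite image under all matrix representations of $\pi_1(M)$, then it has finite image in $\pi_1(M)$. Then $M_u$ is holomorphically convex.
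\end{Th}

\begin{Co}\label{resid}
Let $M$ be a compact K\"ahler manifold. Assume that $\pi_1(M)$ is separated by matrix representations $\xi_0$ and $\xi_i$, $i\in I$, such that all the groups $\xi_i(\Ker\xi_0)$ are torsion free. Then $M_u$ is holomorphically convex. If also $\pi_2(M)=0$, then $M_u$ is Stein.
\end{Co}

Take for $\xi_0$ a faithful representation of $H_1(M,\Z)$, and for $\xi_i$ all complex triangular representations. This recovers Brudnyi's results on the universal covering. The case $I=\emptyset$ is Corollary \ref{linear}(1).

\begin{Rem}
The statement one would most like to have, suggested by [Br], is that $M_u$ is holomorphically convex whenever $\pi_1(M)$ is residually solvable as an abstract group. We neither prove nor disprove it. A counterexample would have to violate the hypothesis of Theorem \ref{crit}.

The surface of [O] contains a connected union of rational curves whose fundamental group has infinite image. The quotient used there to detect this is built inside a pro-$2$ group. Granting that construction, the coverings of this surface defined by $\bigcap_nG_{n,2}$ and by the intersection of the derived series contain a noncompact connected union of compact curves. They are therefore not holomorphically convex, so the bound on $n$ in Theorem \ref{main} cannot be dropped. Nothing below depends on [O].
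\end{Rem}

The proof of (c) follows the plan of [E]. Harmonic maps to buildings give a semipositive form, and one must show that it is generically nondegenerate on every subvariety. On a minimal subvariety where this fails, all representations turn out to be virtually triangular (Section 3). One then needs their diagonal characters to span a Hodge substructure of $H^1$. Over $\C$ this comes from nonabelian Hodge theory, which is not available in characteristic $p$. In Section 4 we obtain it from the Galois action on \'etale fundamental groups and Faltings' theorem.

\section{Representations over Local Fields.}

We use two standard facts. First, an irreducible compact space that is finite over an analytic subset of a variety has a K\"ahler resolution. Second, a surjective map of varieties induces a homomorphism of fundamental groups whose image has finite index, and which is onto if the fibres are connected.

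In this section $M$ is a variety, $G=\pi_1(M)$, $R$ is a finitely generated ring of positive characteristic, and $\xi:G\to GL_n(R)$ is any representation. Its image $\Gamma$ is residually finite by Mal'cev's theorem. A hat denotes the $\Gamma$-covering induced by $\xi$ on a space mapping to $M$.

\medskip
{\bf 2.1.} Let $\cL$ be the set of representations obtained from $\xi$ by ring homomorphisms from $R$ to nonarchimedean local fields. For $\tau\in\cL$ and $\gamma\in G$, let $\ell_\tau(\gamma)$ be the maximum of $\bigl|\log|\lambda|\bigr|$ over the eigenvalues $\lambda$ of $\tau(\gamma)$.

\begin{Lm}\label{finite}
Let $H\subset G$ be a subgroup on which $\ell_\tau=0$ for all $\tau\in\cL$. Then, modulo each minimal prime of $R$, the eigenvalues of the elements of $\xi(H)$ form a finite set of roots of unity. Moreover, $\xi(H)$ is locally finite.
\end{Lm}

\begin{proof}
Let $\mathfrak p$ be a minimal prime, and suppose that $c\in R/\mathfrak p$ is transcendental over $\F_p$. A residue field of $(R/\mathfrak p)\otimes_{\F_p[c]}\F_p(c)$ at a maximal ideal is a finite extension of $\F_p(c)$. Completing it at a pole of $c$, we get a homomorphism to a local field with $|c|>1$.

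So the coefficients of the characteristic polynomials of $\xi(H)$ modulo $\mathfrak p$ are algebraic over $\F_p$. The algebraic elements of $R/\mathfrak p$ form a finite field, which proves the first claim.

Thus $\xi(H)$ is a torsion group modulo $\mathfrak p$, and it is locally finite by Schur's theorem. The kernel of $GL_n(R)\to\prod_{\mathfrak p}GL_n(R/\mathfrak p)$ is nilpotent of finite exponent, so it is locally finite too.
\end{proof}

{\bf 2.2.} Fix a K\"ahler resolution $X\to M$ and let $\tau\in\cL$. Over a finite extension of the field, the semisimplification of $\tau$ is a sum of absolutely irreducible representations. Let $\Delta_\tau$ be the product of the corresponding extended Bruhat--Tits buildings. Its apartments are copies of $\R^n$, glued by translations and permutations of coordinates. The group $\Gamma$ acts on $\Delta_\tau$, and for some constant $c_\tau$
\begin{equation}\label{transl}
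\ell_\tau(\gamma)\leq c_\tau\,d(o,\gamma o)\qquad(o\in\Delta_\tau,\ \gamma\in G).
\end{equation}

\noindent{\bf Theorem ([GS, \S\S6--7], [KS, \S2]).} {\em There is a Lipschitz equivariant map $u_\tau:\widehat X\to\Delta_\tau$ with the following property. Outside a closed invariant set of Hausdorff codimension at least two, $u_\tau$ locally takes values in an apartment, and its coordinates $u_1,\dots,u_n$ are pluriharmonic.}

\medskip
Existence holds because an irreducible representation fixes no point at infinity of the reduced building; the central factors are handled by Hodge theory. These results depend on the building only, not on the characteristic. We recall three standard consequences (see [E, \S3]).

{\bf (A)} {\em The coefficients of $P_\tau(\lambda)=\prod_j(\lambda-2\partial u_j)$ extend to holomorphic symmetric differentials on $X$.} Indeed, they are invariant and bounded, and they are holomorphic off a set of codimension two. At every point $P_\tau$ has $n$ roots $\alpha_j\in T^*X$. So $\Theta_\tau=\sum i\alpha_j\wedge\bar\alpha_j$ is a continuous semipositive form, and its null vectors form an analytic cone $\cN_\tau\subset TX$.

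{\bf (B)} {\em The map $u_\tau$ is constant along $C^1$ paths tangent to $\cN_\tau$.} Indeed, the displacement of $u_\tau$ along a path in the regular set is at most a constant times the $\Theta_\tau$-length of the path. In a chart, almost every translate of a given path lies in the regular set. So the inequality holds for all paths by continuity.

{\bf (C)} {\em $\ddb\,(2d(u_\tau,o)^2)\geq\Theta_\tau$ as currents.} On the regular set this holds because $d(y,o)^2-|y|^2$ is convex on each apartment. It extends across the singular set because the function is locally Lipschitz.

\medskip
{\bf 2.3.} The projectivized tangent bundle of $X$ is compact. So there are $\tau_1,\dots,\tau_k\in\cL$ with
$$
\cN:=\bigcap_{j=1}^k\cN_{\tau_j}=\bigcap_{\tau\in\cL}\cN_\tau .
$$
Put $l=kn$. The ordered $l$-tuples of roots of $\prod_jP_{\tau_j}$ form an analytic subset of $(T^*X)^{\oplus l}$ which is finite over $X$. Let $X^s$ be the normalization of a component dominating $X$, and let $N\to X^s$ be a K\"ahler resolution.

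The roots become holomorphic 1-forms $\alpha_1,\dots,\alpha_l$ on $N$. Let $V$ be their span, and let $g=(\int\alpha_1,\dots,\int\alpha_l)$ be a local primitive. Let $A$ be the quotient of $\Alb(N)$ by the largest subtorus on which $V$ vanishes. Denote the Stein factorization of $a:N\to A$ by $N\to Y\to A$.

Put $\varphi=\sum_j2d(u_{\tau_j},o_j)^2$, with base points $o_j\in\Delta_{\tau_j}$. By (B) and (C), the following hold on $\widehat N$:
\begin{gather}
\text{each $u_\tau$, $\tau\in\cL$, is locally constant on analytic sets where $g$ is;}\label{leaf}\\
\varphi-|g|^2\ \text{ is plurisubharmonic.}\label{psh}
\end{gather}

\begin{Pro}\label{red}
There is a holomorphic surjection $s:M\to S$ with connected fibres onto a normal compact space such that:

{\rm (1)} the fundamental group of every fibre of $s$ has finite image in $\Gamma$;

{\rm (2)} if $f:Z\to M$ is a holomorphic map from a variety and $\xi(f_*\pi_1(Z))$ is finite, then $s\circ f$ is constant;

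{\rm (3)} $N\to S$ factors through a finite surjection $Y\to S$;

{\rm (4)} $S$ is projective if $A$ is.
\end{Pro}

\begin{proof}
The forms $\alpha_j$ vanish on the fibres of $N\to X^s$, so $a$ descends to $X^s$. Let $e$ be the degree of $X^s\to X$. Applying $a$ to the fibres of $X^s\to X$ gives a holomorphic map $X\to\operatorname{Sym}^eA$. Let $s_X:X\to S$ be its Stein factorization. Then (4) holds.

Let $Z\subset N$ be an irreducible analytic subset with image $Z'\subset X$. By the definition of $A$, $a(Z)$ is a point if and only if $V|_Z=0$. This means that the smooth part of $Z'$ is tangent to $\cN$, a condition on $Z'$ alone. If it holds, then $a$ is constant on every component of the preimage of $Z'$ that dominates $Z'$, and hence $s_X(Z')$ is a point. The converse is clear. So $a$ and $N\to S$ contract the same subvarieties, which gives (3).

Let $F$ be a fibre of $s_X$. Then $a$ takes finitely many values on the preimage of $F$ in $N$. By \eqref{leaf}, each $u_\tau$ takes countably many values on $\widehat F$, so it is constant on each connected component. By \eqref{transl} and Lemma \ref{finite}, the finitely generated group $\pi_1(F)$ has finite image in $\Gamma$.

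Now let $Z_1$ be a compact K\"ahler manifold mapping to $N$, and suppose that $\pi_1(Z_1)$ has finite image in $\Gamma$. A finite covering of $Z_1$ lifts to $\widehat N$, and the plurisubharmonic function $\varphi$ is constant on it. By \eqref{psh}, $V$ vanishes on $Z_1$. So $Z_1\to S$ is constant.

Every irreducible component of a fibre of $X\to M$ is dominated by such a $Z_1$. Hence $s_X$ descends to $s:M\to S$. The same argument gives (2). Finally, the fundamental group of a fibre of $s_X$ surjects onto that of the corresponding fibre of $s$, which gives (1).
\end{proof}

\begin{Lm}\label{cover}
There is a finite Galois covering $M'\to M$ with $\Ker\xi\subset\pi_1(M')$ such that $\xi|_{\pi_1(M')}$ factors through $\pi_1(S')$. Here $s':M'\to S'$ is the map of Proposition \ref{red} for $M'$.
\end{Lm}

\begin{proof}
Each fibre of $s$ has a neighbourhood that retracts onto it, and this neighbourhood contains all nearby fibres. By compactness there are finitely many finite subgroups of $\Gamma$ such that the image of $\pi_1$ of any fibre is conjugate into one of them. Choose a normal subgroup $\Gamma'\subset\Gamma$ of finite index meeting each of them trivially, and let $M'$ correspond to $\xi^{-1}(\Gamma')$.

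By (1) and (2), a fibre of $s'$ maps into a fibre of $s$. So its fundamental group has trivial image. Thus the $\Gamma'$-covering of $M'$ is trivial near each fibre of $s'$, and it descends to $S'$.
\end{proof}

{\bf 2.4.} We need the following structure theorem.

\medskip
\noindent{\bf Theorem ([Kaw, Th.~23]).} {\em A connected normal compact complex space which is finite over a complex torus has a finite unramified covering which is a holomorphic torus bundle over a space of general type.}

\medskip
The next lemma reduces semisimple monodromy to the projective case, as in [Z] and [CCE].

\begin{Lm}\label{proj}
Assume that $R$ is a domain and that the Zariski closure of $\Gamma$ has semisimple identity component. Then there are a normal projective variety $S_1$ and a surjection $q:G\to\pi_1(S_1)$ through which $\xi$ factors. The restriction of $q$ to $\pi_1(M')$ is induced by a holomorphic map $M'\to S_1$.
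\end{Lm}

\begin{proof}
Let $Y$ and $A$ be the spaces constructed for $M'$. Then $\xi$ induces a representation of $\pi_1(Y)$ whose image has finite index in $\Gamma$. Apply Kawamata's theorem to $Y$, and let $B$ be a fibre of the torus bundle.

The image of $\pi_1(B)$ is abelian and normal in a subgroup of finite index in $\Gamma$, so it is finite. Apply Proposition \ref{red}(2) to a variety that dominates $B$ and maps to $N$. It shows that $B\to S'$ is constant. This map is also finite, so $B$ is a point. Hence $Y$ is Moishezon. Its image generates $A$, so $A$ is Moishezon and therefore projective. Thus $S'$ is projective.

The group $H=G/\pi_1(M')$ acts on $S'$, because (1) and (2) characterize the fibres of $s'$. By [Se, Prop.~15], $H$ acts freely on some simply connected projective manifold $E$. Put $S_1=(S'\times E)/H$, and let $q$ be the homomorphism
$$
G=\pi_1((M'\times E)/H)\longrightarrow\pi_1(S_1).
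$$
It is surjective, and its kernel is $\Ker s'_*\subset\Ker\xi$. On $\pi_1(M')$ it is induced by $x\mapsto[s'(x),e_0]$, for a point $e_0\in E$.
\end{proof}

\section{Linear Foliations.}

This section proves a connectedness lemma in the spirit of the Lefschetz theorems of Simpson [Si] and Eyssidieux [E, \S5].

Let $Z$ be a connected normal compact space with a finite map to a complex torus. Let $\alpha_1,\dots,\alpha_l$ be holomorphic 1-forms on the torus, and let $g:Z_u\to\C^l$ be their primitive on the universal covering of $Z$. For an irreducible analytic subset $Z'\subset Z$, let $\rk Z'$ be the generic rank of these forms on $Z'$.

\begin{Lm}\label{lef}
Assume that $\rk Z<\dim Z$, and that $\rk Z'=\dim Z'$ for every irreducible $Z'\subsetneq Z$. Let $u$ be a continuous map from $Z_u$ to a metric space, equivariant for an isometric action of $\pi_1(Z)$ and locally constant on the fibres of $g$. Then for some $C$ and all $x,y\in Z_u$,
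$$
d(u(x),u(y))\leq C(1+|g(x)-g(y)|).
$$
\end{Lm}

\begin{proof}
Give $Z_u$ an invariant length metric. We show that $g$ is an open map onto an affine space and has connected fibres.

By Kawamata's theorem, either $Z$ is covered by a torus or $Z$ contains a divisor. In the first case $Z_u$ is a vector space and $g$ is affine, so there is nothing to prove. In the second case $r:=\rk Z$ equals $\dim Z-1$, and we proceed in three steps.

{\em Step 1. The map $g$ is open, with values in an affine space $\C^r$.} No curve germ in a fibre of $g$ projects into a proper analytic subset of $Z$. Otherwise, let $Z'$ be the smallest analytic subset containing the projection of an irreducible such germ. A general point of the germ would lie where $g$ is an immersion on $Z'$, which is absurd.

Let $\alpha_1,\dots,\alpha_r$ be generically independent on $Z$. Any other $\alpha_j$ equals $\sum_{i\leq r}f_i\alpha_i$ with $f_i$ meromorphic on $Z$. Since all the forms are closed, $df_i\wedge\alpha_1\wedge\dots\wedge\alpha_r=0$. So $f_i$ is locally constant on general fibres of $g$, and by the preceding paragraph it is constant. Thus we may regard $g$ as a map to $\C^r$.

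Let $\Sigma\subsetneq Z$ be the analytic set where $Z$ is singular or $g$ is not a submersion. Each fibre meets the preimage of $\Sigma$ in a discrete set. So all fibres have pure dimension one, and $g$ is open by Remmert's theorem.

{\em Step 2. Every $x\in Z_u$ has a neighbourhood $U$ such that $g|_U$ has connected fibres.} Assume $g(x)=0$. Choose a holomorphic function $h$ near $x$, vanishing at $x$ and nonconstant on each branch of $g^{-1}(0)$. Then $\Phi=(g,h)$ is finite at $x$. For a small closed disc $D$, a small ball $B\subset\C^r$ and a suitable neighbourhood $U$, the map $\Phi:U\to B\times D$ is finite, proper and open, and $\Phi^{-1}(0)=\{x\}$. In particular the interior of $U$ is connected.

Let $Q\subset B\times D$ be the image of the set where $\Phi$ is not a local biholomorphism. By Step 1, $Q$ does not contain $\{0\}\times D$. After shrinking $D$ and then $B$, the set $Q$ misses $B\times\partial D$. So $Q$ is finite over $B$. It is an unramified covering, possibly empty, outside a proper analytic subset $B_1\subset B$. Hence
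$$
g:\Phi^{-1}\bigl(((B\setminus B_1)\times D)\setminus Q\bigr)\longrightarrow B\setminus B_1
$$
is a fibre bundle. Its total space is connected because $Z$ is normal. It has a section, obtained by lifting $B\times\{w\}$ with $w\in\partial D$. So its fibres are connected, and so are their closures $U\cap g^{-1}(t)$, $t\notin B_1$.

The map $g:U\to B$ is proper and open. If a fibre over a point of $B_1$ were disconnected, all nearby fibres would be disconnected too. This proves Step 2.

{\em Step 3. The map $g$ is onto $\C^r$ and has connected fibres.} The group $\pi_1(Z)$ acts cocompactly and changes $g$ by translations. By Steps 1 and 2 there are $\eta,\varepsilon>0$ such that:

(i) two points of one fibre at distance less than $3\eta$ lie in the same component of that fibre;

(ii) the image of the open $\eta$-ball around any $x$ contains the open $\varepsilon$-ball around $g(x)$.

By (ii), $g$ is onto. Let $F$ be a component of $g^{-1}(t)$ and let $|t'-t|<\varepsilon$. By (i), (ii) and the connectedness of $F$, the points of $g^{-1}(t')$ at distance less than $\eta$ from $F$ form a nonempty subset of a single component $F'$. Exchanging $t$ and $t'$, we see that they fill $F'$. So the open sets
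$$
\{y:\ |g(y)-t|<\varepsilon,\ \operatorname{dist}(y,F)<\eta\},
$$
indexed by the components $F$ of $g^{-1}(t)$, partition the preimage of the $\varepsilon$-ball around $t$. Each of them meets each fibre over that ball in exactly one component. The space of components of fibres is therefore a connected covering of $\C^r$, hence equal to $\C^r$.

In both cases $u$ is constant on the fibres of $g$, and (ii) holds. By cocompactness, $u$ has uniformly bounded oscillation on $\eta$-balls. Divide the segment from $g(x)$ to $g(y)$ into steps shorter than $\varepsilon$ and lift them by (ii). This gives the inequality.
\end{proof}

\section{Triangular Restrictions.}

Let $Z$ be a compact K\"ahler manifold. Let $\rho$ be a triangularizable representation of $\pi_1(Z)$ over an algebraically closed field $K$, with diagonal characters $\chi_i$. Define $W(\rho)\subset H^1(Z,\Q)$ as the span of the classes $v\circ\chi_i$, for all homomorphisms $v:K^*\to\Q$. An element $\gamma\in\pi_1(Z)$ is annihilated by $W(\rho)$ if and only if all eigenvalues of $\rho(\gamma)$ are roots of unity.

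The space $W(\rho)$ is compatible with pullback. Pullback under a surjection of compact K\"ahler manifolds is an injective morphism of Hodge structures. So in questions about $W(\rho)$ we may replace $Z$ by any compact K\"ahler manifold mapping onto it.

\begin{Pro}\label{hodge}
Let $f:Z\to M$ be a holomorphic map from a compact K\"ahler manifold to a variety. Assume that $\rho\circ f_*$ is triangularizable for every $\rho:\pi_1(M)\to GL_n(K)$, with $K$ algebraically closed of characteristic $p$. Then
$$
W=\sum_\rho W(\rho\circ f_*)
$$
is a Hodge substructure of $H^1(Z,\Q)$.
\end{Pro}

{\bf 4.1.} We first prove a projective version. The Galois action on deformation rings is used as in de Jong [dJ]. Esnault and Kerz [EK] used Faltings' theorem in a similar way, for Galois invariant sets of rank one $\ell$-adic local systems.

\begin{Lm}\label{galois}
Let $h:Z\to S_1$ be a morphism from a projective manifold to a normal projective variety, and put $\Pi=\pi_1(S_1)$. Let $\operatorname{Spec}O$ be a reduced irreducible component of the $\F_p$-scheme $\Hom(\Pi,PGL_k)$, and let $\tau':\Pi\to PGL_k(O)$ be the tautological homomorphism. Assume that $\sigma=\Ad\tau'\circ h_*$ is triangularizable over an algebraic closure of $\operatorname{Frac}O$. Then $W(\sigma)$ is a Hodge substructure.
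\end{Lm}

\begin{proof}
The diagonal characters $\chi_i$ of $\sigma$ take values in a finite extension $L$ of $\operatorname{Frac}O$. Their values are units of the normalization $O_1$ of $O$ in $L$.

Choose a smooth closed point $x_1$ of $\operatorname{Spec}O_1$ whose image $x$ is a smooth point of $\operatorname{Spec}O$ lying on no other component. Let $\widehat O$ and $\widehat O_1=\F_q[[t_1,\dots,t_e]]$ be the completions at $x$ and $x_1$, and let $\mathfrak m$ be the maximal ideal of $\widehat O_1$. The map $\widehat O\to\widehat O_1$ is finite, and both rings are domains of dimension $e$. So it is injective.

{\em Step 1. The group $U=O_1^*\cap(1+\mathfrak m)$ is free abelian of finite rank, and $U\otimes\Z_p\to1+\mathfrak m$ is injective.} (This is the function field form of Leopoldt's conjecture; compare [Ki].)

Modulo constants, $O_1^*$ embeds in the group of divisors at infinity of a normal projective closure. So it is finitely generated. The pro-$p$ group $1+\mathfrak m$ is torsion free, so $U$ is free.

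Suppose that $u\in U$ is a $p$-th power in $\widehat O_1$. Then $du=0$ in the completion, hence in $\Omega_{L/\F_p}$, because $x_1$ is smooth. So $u=w^p$ with $w\in L$, and $w\in U$ by normality.

Now suppose that $\prod u_j^{a_j}=1$, where the $u_j$ form a basis of $U$ and the $a_j\in\Z_p$ are not all zero. Since $1+\mathfrak m$ is torsion free, we may assume that some $a_j$ is a unit. Replace each $a_j$ by an integer congruent to it modulo $p$. We obtain an element of $U\setminus U^p$ which is a $p$-th power in $\widehat O_1$, a contradiction.

{\em Step 2. Galois invariance.} Let $H$ be $H_1(Z,\Z)$ modulo torsion, and let $\Lambda\subset H$ be the annihilator of $W(\sigma)$. It is the common kernel of the characters $\chi_i^{q-1}:H\to U$. By Step 1, the common kernel of their continuous extensions $H\otimes\Z_p\to1+\mathfrak m$ is $\Lambda\otimes\Z_p$.

The group $PGL_k(\widehat O)$ is profinite, so $\tau'$ extends continuously to the profinite completion $\widehat\Pi$. By continuity, the $\chi_i$ remain the eigenvalues of $\sigma$ on $\widehat\pi_1(Z)$. So the preimage of $\Lambda\otimes\Z_p$ in $\widehat\pi_1(Z)$ is the set $\mathcal U$ of those $\gamma$ for which the characteristic polynomial of $\sigma(\gamma)$ has coefficients algebraic over $\F_p$. Since $\widehat O\subset\widehat O_1$, this condition can be read in $\widehat O$.

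The varieties $Z$ and $S_1$, the map $h$ and the base points are defined over a finitely generated subfield $k_0\subset\C$. Its absolute Galois group acts continuously on $\widehat\pi_1(Z)$ and $\widehat\Pi$, compatibly with $h_*$. After a finite extension of $k_0$, it fixes the reduction of $\tau'$ at $x$, which is a homomorphism to a finite group.

Let $\theta$ be an element of this Galois group. Then $\tau'\circ\theta|_\Pi$ is an $\widehat O$-point of $\Hom(\Pi,PGL_k)$ centred at $x$. The ring $\widehat O$ is a domain, and only one component passes through $x$. So this point is given by a continuous ring homomorphism $\theta^*:\widehat O\to\widehat O$. Thus $\tau'\circ\theta=\theta^*\circ\tau'$ on $\Pi$, and hence on $\widehat\Pi$. It follows that $\theta(\mathcal U)\subset\mathcal U$. So $\Lambda\otimes\Q_p$ is a Galois submodule of the rational Tate module $H\otimes\Q_p$ of $\Alb(Z)$.

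{\em Step 3.} We use Faltings' theorem over finitely generated fields of characteristic zero [FW, Ch.~VI]. It states that the rational Tate module is semisimple, and that its Galois endomorphisms come from $\operatorname{End}(\Alb Z)\otimes\Q_p$. So some $\pi\in\operatorname{End}(\Alb Z)\otimes\Q_p$ has image $\Lambda\otimes\Q_p$. Put
$$
I=\{u\in\operatorname{End}(\Alb Z)\otimes\Q:\ u(H\otimes\Q)\subset\Lambda\otimes\Q\}.
$$
This space is defined by linear equations over $\Q$, so $\pi\in I\otimes\Q_p$. Therefore $\Lambda\otimes\Q=\sum_{u\in I}u(H\otimes\Q)$. This is a Hodge substructure, and so is its annihilator $W(\sigma)$.
\end{proof}

{\bf 4.2. Proof of Proposition \ref{hodge}.} Put $G=\pi_1(M)$. By adding trivial summands, the hypothesis and the sum defining $W$ extend to representations of rank at most $n$. It suffices to find, for each irreducible $\rho$ of rank at most $n$, a Hodge substructure lying between $W(\rho\circ f_*)$ and $W$.

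Write $\rho=\operatorname{Ind}_{G_1}^G\rho_1$ with $\rho_1$ primitive of rank $k$, and let $M_1\to M$ correspond to $G_1$. After a finite covering of $Z$, the map $f$ has $[G:G_1]$ lifts $f_j:Z\to M_1$. For every representation $\rho_2$ of $G_1$ of rank $k$,
$$
(\operatorname{Ind}\rho_2)\circ f_*=\bigoplus_j\rho_2\circ f_{j*}.
$$
So each $f_j$ satisfies the hypothesis in rank $k$, and its space $W$ is contained in that of $f$. We may therefore assume that $\rho$ is primitive of rank $k=n$.

The eigenvalues of a matrix are roots of unity if and only if their product and their ratios are. Hence
$$
W(\rho\circ f_*)=W(\det\rho\circ f_*)+W(\Ad\rho\circ f_*).
$$
The first summand lies in $f^*H^1(M,\Q)$. This is a Hodge substructure, being the image of a morphism of mixed Hodge structures (see [Fu] for nonalgebraic $M$). It lies in $W$, because $H_1(M,\Z)$ modulo torsion embeds in the multiplicative group of a large field of characteristic $p$.

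Consider the second summand. Since $\rho$ is irreducible, the identity component of the Zariski closure of $\rho(G)$ is reductive. The group $G$ permutes the weight spaces of its connected centre, so by primitivity this centre consists of scalars. Thus Lemma \ref{proj} applies to $\Ad\rho$. The projectivization of $\rho$ therefore equals $\tau\circ q$, with $q:G\to\Pi=\pi_1(S_1)$ and $\tau:\Pi\to PGL_k(K)$. Let $\operatorname{Spec}O$ be a component of $\Hom(\Pi,PGL_k)$ containing $\tau$, with tautological homomorphism $\tau'$.

We claim that $\tau'\circ q$ lifts to a representation $\rho':G\to GL_k(K')$, where $K'$ is an algebraic closure of $\operatorname{Frac}O$. Let $\overline O$ be the integral closure of $O$ in $K'$. The morphism $SL_k\to PGL_k$ is finite and surjective, so each $\tau'(q(\gamma))$ has a lift $\lambda(\gamma)\in SL_k(\overline O)$. We have
$$
\lambda(\gamma)\lambda(\gamma')=c(\gamma,\gamma')\lambda(\gamma\gamma'),
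$$
where $c$ takes values in $\overline\F_p^{\,*}$.

The homomorphism $O\to K$ defining $\tau$ extends to $\overline O$, and it identifies the two copies of $\overline\F_p$. It sends $\lambda(\gamma)$ to $b(\gamma)\rho(\gamma)$ for some $b(\gamma)\in K^*$. So $c$ is the coboundary of $b$. The group $\overline\F_p^{\,*}$ is divisible, so there is a retraction $K^*\to\overline\F_p^{\,*}$. Composing $b$ with it gives a function $b'$ with the same coboundary. Then $\rho'=\lambda/b'$ is the required lift.

By hypothesis $\rho'\circ f_*$ is triangularizable. Eigenvalues that are roots of unity remain so under specialization. Hence
$$
W(\Ad\rho\circ f_*)\subset W(\Ad\rho'\circ f_*)\subset W.
$$
It remains to see that the middle term is a Hodge substructure. After a finite covering of $Z$, the homomorphism $q\circ f_*$ is induced by a holomorphic map $Z\to S_1$. After a modification of $Z$, this map factors through a surjection onto a projective resolution $Z_1$ of its image. Replacing $Z_1$ by a finite unramified covering, we may assume that $\pi_1(Z)\to\pi_1(Z_1)$ is onto. Then Lemma \ref{galois} applies to $Z_1\to S_1$, and the middle term is the pullback of the Hodge substructure it provides. \hfill$\Box$

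\section{Proof of Theorem \ref{main}.}

Let $R$ be the coordinate ring of the scheme $\Hom(\pi_1(M),GL_n)$ over $\Z/m$, and let $\xi$ be the tautological representation. Every representation over a ring killed by $m$ is a specialization of $\xi$. So $\Ker\xi=G_{n,m}(M)$.

Take $M'$ as in Lemma \ref{cover}. From now on $s$, $S$, $N$, $Y$, $A$ and $V$ denote the objects of Section 2 for $M'$. Assertions (a) and (b) follow from Lemma \ref{cover} and Proposition \ref{red}.

Let $\widehat S\to S$ be the covering in (c). Let $\widehat Y$ and $\widehat N$ be its pullbacks to $Y$ and $N$. By \eqref{leaf}, the maps $u_\tau$ and the function $\varphi$ descend to $\widehat Y$, and \eqref{leaf} holds there too. We shall prove that $\widehat Y$ is Stein. Then so is its finite image $\widehat S$. Since $M_u/G_{n,m}(M)=M'\times_S\widehat S$ is proper over $\widehat S$, this will finish the proof.

\medskip
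{\bf 5.1.} The main point is the following.

\begin{Pro}\label{rank}
The forms in $V$ have generic rank $\dim Z$ on every irreducible analytic subset $Z\subset Y$.
\end{Pro}

\begin{proof}
Suppose not, and let $Z$ be the normalization of a counterexample of minimal dimension. Lemma \ref{lef} applies to each $u_\tau$ on $Z_u$. Let $g_*(\gamma)\in\C^l$ be the vector of periods of $\gamma\in\pi_1(Z)$. Apply the lemma and \eqref{transl} to $\gamma^j$, divide by $j$, and let $j\to\infty$. This gives
\begin{equation}\label{per}
\ell_\tau(\gamma)\leq C_\tau|g_*(\gamma)|\qquad(\tau\in\cL,\ \gamma\in\pi_1(Z)).
\end{equation}
In particular, every $\ell_\tau$ vanishes on the commutator subgroup of $\pi_1(Z)$.

Fix a minimal prime of $R$. Reduce $\xi|_{\pi_1(Z)}$ modulo this prime, and take the semisimplification over an algebraically closed field. Its restriction to the commutator subgroup is semisimple by Clifford's theorem. It has finitely many eigenvalues by Lemma \ref{finite}, so it has finite image by Burnside's theorem. The image of $\pi_1(Z)$ in the semisimplification is thus finitely generated with finite commutator subgroup, hence virtually abelian.

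There are finitely many minimal primes. So some subgroup $H\subset\pi_1(Z)$ of finite index is triangularizable modulo each of them. Under every specialization of $\xi$ to an algebraically closed field, $[H,H]$ then consists of unipotent matrices. By Kolchin's theorem $H$ is triangularizable under all these specializations.

Choose a compact K\"ahler manifold $Z_1$ with a surjection $Z_1\to Z$ and a compatible map $Z_1\to N$, such that $\pi_1(Z_1)$ maps into $H$. Proposition \ref{hodge} applies to $Z_1\to M$ for each prime $p$ dividing $m$. Let $W\subset H^1(Z_1,\Q)$ be the sum of the resulting Hodge substructures.

Consider the classes $\log|\chi|$, where $\chi$ is a diagonal character of some $\tau\in\cL$ on $\pi_1(Z_1)$. They are real multiples of elements of $W$. If $\gamma$ is annihilated by all of them, then $\xi(\gamma)$ has finite order by Lemma \ref{finite}, so $\gamma$ is annihilated by $W$. Hence these classes span $W\otimes\R$.

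The inequality $\bigl|\log|\chi(\gamma)|\bigr|\leq C_\tau|g_*(\gamma)|$ given by \eqref{per} extends to $H_1(Z_1,\R)$ by homogeneity and continuity. So $\log|\chi|$ vanishes on the kernel of $g_*$, and it is the class of $\operatorname{Re}\alpha$ for some $\alpha\in V$. We conclude that
$$
W\otimes\R\subset\{[\operatorname{Re}\alpha|_{Z_1}]:\ \alpha\in V\}.
$$

Since $W$ is a Hodge substructure, there is a holomorphic map $b:Z_1\to B$ to a complex torus with $b^*H^1(B,\Q)=W$. A holomorphic 1-form on $Z_1$ is determined by the class of its real part. So $b^*H^0(B,\Omega^1)\subset V|_{Z_1}$, and $\dim b(Z_1)\leq\rk Z$.

Let $F$ be a component of a general fibre of $b$. Then $W$ vanishes on $F$, so $\xi(\pi_1(F))$ is finite by Lemma \ref{finite}. By Proposition \ref{red}, $F$ maps to a point of $S$, and hence to a point of $Z$. Therefore $\dim Z\leq\dim b(Z_1)\leq\rk Z$, a contradiction.
\end{proof}

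{\bf 5.2.} We construct a strictly plurisubharmonic exhaustion of $\widehat Y$; compare [E, \S4.1]. Let $\Theta=\sum i\alpha_j\wedge\bar\alpha_j$, regarded as a constant semipositive form on $A$. Let $Y_0=a(N)\subset A$.

\begin{Lm}\label{kahler}
For every closed analytic subset $Z\subset Y_0$ there is $\psi\in C^\infty(A)$ such that $\Theta+\ddb\psi$ is positive definite on $T_zA$ for all $z\in Z$.
\end{Lm}

\begin{proof}
We use induction on $\dim Z$, starting from the empty set. Let $Z'\subset Z$ be the analytic set where $Z$ is singular or $\Theta$ is degenerate on $TZ$. It is nowhere dense in $Z$ by Proposition \ref{rank}. Let $\psi'$ work for $Z'$, and hence on an open neighbourhood $U$ of $Z'$.

For $0<\varepsilon\leq1$ the form $\Theta+\varepsilon\,\ddb\psi'$ is positive on $U$. For small $\varepsilon$ it is also positive on $TZ$ along the compact set $Z\setminus U$.

Let $\psi''$ be obtained by gluing, with a partition of unity, the functions $\sum|f_\nu|^2$, where the $f_\nu$ are local generators of the ideal of $Z$. Along $Z$ the form $\ddb\psi''$ is semipositive, and at smooth points its kernel is $TZ$. So $\psi=\varepsilon\psi'+C\psi''$ works for large $C$.
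\end{proof}

Take $\psi$ for $Z=Y_0$, and write $a$ also for the maps from $Y$ and $\widehat Y$ to $A$.

The continuous function $\varphi-|g|^2$ is plurisubharmonic on $\widehat Y$. Indeed, by [FN, Th.~5.3.1] it suffices to check this on holomorphic discs. A germ of a disc lifts to $\widehat N$ after a substitution $t\mapsto t^j$, and there \eqref{psh} applies. So $\varphi+\psi\circ a$ is locally the sum of a continuous plurisubharmonic function and the pullback of a smooth function with Levi form $\Theta+\ddb\psi$. This form is uniformly positive near $Y_0$.

Since $Y\to A$ is finite, we can cover $Y_0$ by finitely many open sets $U_j\subset A$ with two properties. First, each component of the preimage of $U_j$ in $Y$ is evenly covered by relatively compact sheets in $\widehat Y$. Second, there is a bounded holomorphic vector function $w_j$ on this preimage such that $(a,w_j)$ is an embedding. Choose $\theta_j\in C_0^\infty(U_j)$ with $\sum\theta_j^2=1$ near $Y_0$.

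Fix a connected component of $\widehat Y$, and let $\widehat U_\nu$ be the sheets in it, with $\widehat U_\nu$ lying over $U_{j(\nu)}$. Join two sheets by an edge if they meet. The resulting graph is connected and locally finite. Let $c_\nu$ be the distance in it from a fixed vertex to $\widehat U_\nu$. Put
$$
\delta=\sum_\nu(\theta_{j(\nu)}\circ a)^2\,\bigl(c_\nu+|w_{j(\nu)}|^2\bigr),
$$
where the $\nu$-th term is extended by zero outside $\widehat U_\nu$. This is an exhaustion function.

Near any point, the $c_\nu$ that occur differ by at most one, and adding a common constant to them does not change $\ddb\delta$. By the Cauchy--Schwarz inequality, on local extensions to an ambient space,
$$
\ddb\delta\ \geq\ \tfrac12\sum_j\theta_j^2\,|dw_j|^2-C_0|da|^2 ,
$$
with $C_0$ independent of the point. At each point some $\theta_j$ is nonzero, and $(a,w_j)$ is an embedding there. So for large $C$ the function $\delta+C(\varphi+\psi\circ a)$ is continuous and strictly plurisubharmonic. It is an exhaustion because $\varphi\geq0$ and $\psi$ is bounded.

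By Narasimhan's theorem [N], a complex space with such a function is Stein. This proves (c), and with it Theorem \ref{main}. \hfill$\Box$

\section{Proofs of Theorem \ref{rings} and Other Results.}

{\bf Proof of Theorem \ref{rings}.} Let $R$ be the coordinate ring of $\Hom(\pi_1(M),GL_n)$ over $\Z$. It is Noetherian, so its ideal $J$ of $\Z$-torsion elements is killed by some $m\geq2$. If $my\in J$, then $y\in J$ and so $my=0$. Hence $J\cap mR=0$, and $R$ embeds in $(R\otimes\C)\times R/mR$. Therefore
$$
G_n(M)=G_{n,\C}(M)\cap G_{n,m}(M),
$$
where $G_{n,\C}(M)$ is the intersection of the kernels of all representations of rank $n$ over all $\C$-algebras.

The covering $M_u/G_{n,\C}(M)$ is holomorphically convex by [CCE, Th.~3]. The covering $M_u/G_{n,m}(M)$ is holomorphically convex by Theorem \ref{main}. Finally, $M_u/G_n(M)$ is a component of their fibre product over $M$, so it is a closed submanifold of their product. \hfill$\Box$

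\medskip
{\bf Proof of Corollary \ref{linear}.} We have $G_n(M)=\{e\}$ in case (1), and $G_{n,p}(M)=\{e\}$ in case (2). \hfill$\Box$

\medskip
{\bf Proof of Theorem \ref{crit}.} Let $r_n:M_u/G_n(M)\to T_n$ be the Remmert reduction, so that $T_n$ is Stein. The covering group acts properly discontinuously on $T_n$, and passing to quotients gives a map $s_n:M\to S_n$. Its fibres are the maximal connected analytic subsets whose fundamental group has finite image in $\pi_1(M)/G_n(M)$.

Since $G_{n+1}(M)\subset G_n(M)$, the analytic subsets $M\times_{S_n}M$ of $M\times M$ decrease. So they are constant from some $n$ on. For this $n$, the fundamental groups of the fibres of $s_n$ have finite image under every matrix representation. By hypothesis they have finite image in $\pi_1(M)$.

It follows that each point of $T_n$ has a neighbourhood $U$ such that every component of the preimage of $U$ in $M_u$ is proper over $U$. The Stein factorizations of these components glue to maps $M_u\to T\to T_n$, the first of which is proper. The preimage of each such $U$ in $T$ is a disjoint union of spaces finite over $U$. By Le Barz's theorem [LB], a space with this property over a Stein space is Stein. So $M_u$ is holomorphically convex. \hfill$\Box$

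\medskip
{\bf Proof of Corollary \ref{resid}.} Let $H\subset\pi_1(M)$ be a subgroup with finite image under all matrix representations. Then $H_0=H\cap\Ker\xi_0$ has finite index in $H$. Each $\xi_i(H_0)$ is finite and torsion free, so $H_0=\{e\}$. Thus $H$ is finite, and Theorem \ref{crit} applies.

If $\pi_2(M)=0$, the K\"ahler form is exact on $M_u$. Then $M_u$ has no compact analytic subset of positive dimension, and it is Stein. \hfill$\Box$

\end{document}
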